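\documentclass[letterpaper]{scrartcl}
\usepackage{amssymb, amsthm, mathtools, cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title{\raggedright The Anderson Transition in Non-Hermitian Power-Law Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We consider real symmetric Gaussian matrices on a $d$-dimensional torus whose entries decay like $|x-y|^{-\alpha}$ beyond a band width $W$, perturbed by a complex random potential of strength $\lambda$. For every $d\ge1$ and $d/2<\alpha<d$, we prove that the eigenfunctions undergo a transition at $\lambda^2=(1+o(1))\,d\log W$, where $W$ is large but independent of the volume. Above this threshold they are localized, although the hopping is not summable. Below it, all bulk eigenfunctions are spread over a power of the volume. This establishes the disorder-driven transition predicted by De Tomasi and Khaymovich for real hopping of large band width, and determines its location.
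\bigskip

\section{Introduction}
Hermitian power-law random band matrices, whose entries have typical size $|x-y|^{-\alpha}$, are expected to be delocalized for $\alpha<d$ no matter how strong the diagonal disorder is \cite{Lev,MFDQS}. De Tomasi and Khaymovich \cite{DK} predicted that random gain and loss changes this picture. A complex potential spreads the levels over a planar region, which makes resonances rarer. On the basis of resonance counting and numerics, they argued that for $d/2<\alpha<d$ there is a transition as the strength of the disorder varies, even in one dimension, and that the localized eigenfunctions decay with the exponent $\alpha$. This article proves the existence of both phases and locates the transition to leading order.

Let $W\le L$ be powers of two and let $\Lambda=(\mathbb{Z}/L\mathbb{Z})^d$ carry the periodic maximum distance. We write $N=L^d$, $M=W^d$ and $\beta=2\alpha-d>0$, and define the variance profile by
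\[S_{xy}=\mathrm{const}\cdot\big(1+|x-y|/W\big)^{-2\alpha},\qquad \sum_y S_{xy}=1,\]
so that the constant is comparable to $M^{-1}$. Our ensemble is
\[H=X+\lambda V.\]
Here $X$ is a real symmetric matrix with independent (up to symmetry) centered Gaussian entries of variance $(1+\delta_{xy})S_{xy}$. The diagonal matrix $V$ is independent of $X$, and its entries are independent and uniformly distributed on a bounded open set $U\subset\cc$ of area $\pi$, such as a disc or a square. The eigenvalues $z_j$ of $H$ are almost surely simple, and $\psi_j$ denotes the $\ell^2$-normalized right eigenfunctions. Since $H=H^T$, these are also the transposed left eigenfunctions.

The rigorous results closest to this problem concern other regimes. In the Hermitian case, Aizenman and Molchanov \cite{AM} proved localization at strong disorder for summable hopping; see \cite{JS} for recent refinements. For one-dimensional Hermitian power-law band matrices with $1/2<\alpha<1$, Fan, Yang and Yin \cite{FYY} showed that the localization length exceeds every power of $W$. In the non-Hermitian case, Cipolloni, Erd\H{o}s and Henheik \cite{CEH} treated the mean-field Rosenzweig--Porter model on polynomial scales, and Han \cite{Han} studied one-dimensional Gaussian block band matrices, whose transition occurs at $W\approx\sqrt N$. We know of no earlier proof of either phase of $H$ with $W$ and $\lambda$ fixed as $L\to\infty$.

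Our first main result bounds an eigenfunction correlator uniformly in the volume.
\begin{theorem}[Localization]\label{loc}
Let $\alpha>d/2$ and $\epsilon,s\in(0,1)$. There exist $\lambda_0,C<\infty$ such that, if $\lambda\ge\lambda_0$ and $\log M\le(1-\epsilon)\lambda^2$, then
\[\ee\sum_{z_j\in\lambda D}|\psi_j(x)|^2|\psi_j(y)|^2\le C\,|D|\,S_{xy}^{\,s}\]
for all $L\ge W$, all $x\ne y$ and all Borel sets $D\subset\cc$.
\end{theorem}
Section \ref{locsec} is devoted to the proof of Theorem \ref{loc}.

The theorem applies to every band width, including $W=1$. For $s>d/(2\alpha)$ and $R\ge1$ it gives
\begin{equation}\label{tail}
\frac1N\,\ee\sum_{z_j\in\lambda D}\ \sum_{|x-y|>RW}|\psi_j(x)|^2|\psi_j(y)|^2\le C|D|\,M^{1-s}R^{d-2\alpha s},
\end{equation}
so a typical eigenfunction lives on a region whose size does not depend on $L$. The second main result shows that this fails on the other side of the same threshold.
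\begin{theorem}[Delocalization]\label{deloc}
Let $d/2<\alpha<d$ and $\epsilon\in(0,1)$, and let $D\subset U$ be compact. There exists $\lambda_0<\infty$ such that, if $\lambda\ge\lambda_0$ and $\lambda^2\le(1-\epsilon)\log M$, then for all $\kappa,k>0$
\[\pp\Big(\max_{z_j\in\lambda D}\|\psi_j\|_\infty>L^{-(d-\alpha)+\kappa}\Big)\le C\,L^{-k}\]
with a constant $C$ that does not depend on $L$.
\end{theorem}
We prove Theorem \ref{deloc} in Sections \ref{delocsec} and \ref{stabsec}.

Both theorems concern almost all of the spectrum. Indeed, we will check in Section \ref{delocsec} that
\begin{equation}\label{dos}
\Big|\frac1N\,\ee\sum_j\varphi(z_j/\lambda)-\frac1\pi\int_U\varphi\,\Big|\le C\lambda^{-1/2}\|\Delta\varphi\|_{L^1},\qquad\varphi\in C_c^\infty(\cc).
\end{equation}

The localization proof builds on the fractional moment method \cite{AM}. To obtain the sharp constant, we take fractional moments of weighted $\ell^2$-norms rather than of single entries. We pass to eigenfunctions by trading a potential value for an eigenvalue, a planar form of the spectral averaging in \cite{SW,Duc}. The delocalization proof uses Girko's Hermitization \cite{Gir} and shows that the density of singular values of $H-z$ at zero stays positive. Splitting off blocks from the Gaussian Orthogonal Ensemble (GOE) at dyadic scales, and controlling their effect by Wegner estimates \cite{Weg}, is a technique of von Soosten and Warzel for the ultrametric ensemble \cite{vSW1}; see also \cite{vSW2}. We combine it with subordination \cite{Bia}, derived by integration by parts and the Poincar\'e inequality as in \cite{HT}. The remaining couplings between our blocks are not small, so the blocks are not independent. The new ingredient is a rigidity argument which does not need them to be.

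Thus, for each $d/2<\alpha<d$ and each large fixed $W$, the ensemble has an Anderson transition with critical disorder $\lambda^2\sim d\log W$. Our results leave out several parts of the picture in \cite{DK}. The simulations there use complex Hermitian, uniformly distributed hopping with $W\approx1$, whereas our hopping is real and Gaussian and Theorem \ref{deloc} needs large $W$. We do not treat level statistics, and we expect that the exponent $d-\alpha$ in Theorem \ref{deloc} can be improved to $d/2$.

\section{Proof of Localization}\label{locsec}
We may assume that $s>d/(2\alpha)$, and we fix $p$ with $\max\{s,1/2\}<p<1$. Let $z\in\cc$. For $\Lambda'\subset\Lambda$, let $G$ be the inverse of the restriction of $H-z$ to $\Lambda'$, extended by zero. A superscript $(y)$ indicates that the site $y$ has been removed. With $\xi=(X_{uy})_{u\in\Lambda'\setminus\{y\}}$, the Schur complement formula reads
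\begin{equation}\label{schur}
G=G^{(y)}+\frac{\phi\phi^T}{\lambda V_y-\Sigma},\qquad\phi=\delta_y-G^{(y)}\xi,\qquad\Sigma=z-X_{yy}+\xi^TG^{(y)}\xi.
\end{equation}
Neither $\phi$ nor $\Sigma$ depends on $V_y$, and $\lambda V_y$ has a density bounded by $1/(\pi\lambda^2)$.

For a power of two $R$, we introduce
\[w_x(y)=\Big(1+\frac{|x-y|}{RW}\Big)^{-2\alpha},\qquad\|f\|_x^2=\sum_yw_x(y)|f(y)|^2.\]
We fix $R$ so large that
\begin{equation}\label{superharm}
\sum_yS_{uy}w_x(y)\le(1+\epsilon/2)\,w_x(u)\qquad\text{for all }u,x.
\end{equation}
To see that this is possible, note that the terms with $|y-u|\le\sqrt R\,W$ contribute at most $(1+R^{-1/2})^{2\alpha}w_x(u)$. The remaining terms have $S$-mass $O(R^{-\beta/2})$, and they satisfy $w_x(y)\le4^\alpha w_x(u)$ unless $|u-x|>RW$ and $|y-x|<|u-x|/2$. In that last case $S_{uy}\le CM^{-1}R^{-2\alpha}w_x(u)$. Since $\sum_yw_x(y)\le CMR^d$, these terms contribute $O(R^{-\beta})w_x(u)$.

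Now fix a site $o$ and set
\[\tau(x)=\max_{\Lambda'\subset\Lambda}\ee\|G\delta_o\|_x^{2p}.\]
Because $p<1$, \eqref{schur} shows that $\ee|G_{oo}|^{2p}\le C$ and, by induction on $|\Lambda'|$, that $\tau$ is finite.

\begin{theorem}\label{fm}
Under the hypotheses of Theorem \ref{loc}, $\tau(x)\le Cw_x(o)^s$ uniformly in $z$.
\end{theorem}
\begin{proof}
Fix $x$ and $\Lambda'\ni o$, and write $f=G\delta_o$, $w=w_x$ and $\|\cdot\|=\|\cdot\|_x$. Let $R'\ge1$ be a large constant. Call $y$ near if $|y-x|\le R'RW$, and far otherwise. Constants $C'$ may depend on $R'$, but constants $C$ may not. We start from
\begin{equation}\label{split}
\|f\|^{2p}\le\sum_{y\ne o\text{ near}}w(y)|f(y)|^2\|f\|^{2p-2}+w(o)^p|f(o)|^{2p}+\|1_{\rm far}f\|^{2p}.
\end{equation}

Let $y\in\Lambda'\setminus\{o\}$ be near. By \eqref{schur}, $f=a+b\phi/h$ and $f(y)=b/h$, where
\[a=G^{(y)}\delta_o,\qquad b=-\xi^Ta,\qquad h=\lambda V_y-\Sigma.\]
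With $h_0=|b|\,\|\phi\|/\|a\|$, the triangle inequality gives $\|f\|\ge\|a\|\,\big|1-h_0/|h|\big|$. Since $1/2<p<1$, we have $|1-1/r|^{2p-2}=1_{r>1}+k(r)$ with $k\ge0$ and $\int_0^\infty k(r)\,dr/r<\infty$. Integration over $V_y$ therefore yields
\begin{equation}\label{logbound}
\ee_{V_y}|f(y)|^2\|f\|^{2p-2}\le\frac{|b|^2\|a\|^{2p-2}}{\lambda^2}\Big(\log_+\frac{\lambda^2}{h_0^2}+C\Big).
\end{equation}

Next, we average over $\xi$. Since $y$ is near, $S_{yu}\le C'w(u)/M$, and so
\[\ee_\xi|b|^2=\sum_uS_{yu}|a(u)|^2\le C'\|a\|^2/M.\]
Put $\Phi=\ee_\xi\|\phi\|^2\ge w(y)\ge1/C'$. Then
\[\log_+\frac{\lambda^2}{h_0^2}\le1_{\Phi\le M}\log M+C'+\log\lambda^2+\log_+\frac{\|a\|^2}{M|b|^2}+\log_+\frac{\Phi}{\|\phi\|^2}.\]
After multiplication by $|b|^2$, the fourth term is at most $\|a\|^2/M$. The last term has a bounded second moment. Indeed, $\|\phi\|^2$ is a non-negative quadratic polynomial in a Gaussian vector, so $\pp_\xi(\|\phi\|^2\le r\Phi)\le C\sqrt r$ by \cite{CW}. Hence, with $\Psi_y(g)=\|g\|^{2p-2}\sum_uS_{yu}|g(u)|^2$,
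\begin{equation}\label{onestep}
\ee_{V_y,\xi}|f(y)|^2\|f\|^{2p-2}\le\frac{\log M}{\lambda^2}\,1_{\Phi\le M}\Psi_y(a)+C'\,\frac{\log\lambda}{\lambda^2}\,\frac{\|a\|^{2p}}M.
\end{equation}

On the event $\Phi\le M$ we may replace $a$ by $f$. In fact, $\ee_{V_y}|h|^{-1}\le2/\lambda$ gives
\[\ee_{V_y,\xi}\|f-a\|\le\frac2\lambda\big(\Phi\,\ee_\xi|b|^2\big)^{1/2}\le\frac{C'}\lambda\|a\|.\]
Thus $\|f-a\|\le\lambda^{-1/2}\|a\|$ except with conditional probability $C'\lambda^{-1/2}$. On this ball, $\Psi_y$ is bounded by $C'\|a\|^{2p}/M$ and varies by at most $C'\lambda^{-1/2}\|a\|^{2p}/M$. Since $\log M\le(1-\epsilon)\lambda^2$, \eqref{onestep} becomes
\[\ee|f(y)|^2\|f\|^{2p-2}\le(1-\epsilon)\,\ee\Psi_y(f)+C'\lambda^{-1/2}\tau(x)/M.\]
There are at most $C'M$ near sites. By \eqref{superharm}, the first term in \eqref{split} therefore has expectation at most $(1-\epsilon/2+C'\lambda^{-1/2})\tau(x)$.

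For the last term in \eqref{split}, we tile $\Lambda$ by cubes of side $RW$ and pick one far site $x'$ in each cube that contains one. Then $\|1_{\rm far}f\|^{2p}\le C\sum_{x'}w_x(x')^p\|f\|_{x'}^{2p}$. If $\lambda\ge\lambda_0(R')$, maximizing over $\Lambda'$ yields
\[\tau(x)\le Cw_x(o)^p+C(R')^{-2\alpha(p-s)}\sum_{x'}w_x(x')^s\tau(x').\]
Because $2\alpha s>d$, we have $\sum_{x'}w_x(x')^sw_{x'}(o)^s\le Cw_x(o)^s$. For large $R'$, the finite number $T=\max_x\tau(x)/w_x(o)^s$ thus satisfies $T\le C+T/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
We use \eqref{schur} with $\Lambda'=\Lambda$ at the site $x$, and regard $\phi$ and $\Sigma$ as functions of $z$. For $y\ne x$, Jensen's inequality in $\xi$ and Theorem \ref{fm} with $o=y$ give
\[\ee|\phi(y)|^{2p}\le\ee\Big(\sum_uS_{xu}|G^{(x)}_{uy}|^2\Big)^p\le CM^{-p}\tau(x)\le CS_{xy}^{\,s}.\]
Almost surely, $H$ has simple spectrum disjoint from that of $H^{(x)}$, since the relevant discriminant and resultant are non-zero polynomials in the entries. The eigenvalues are then the solutions of $\Sigma(z)=\lambda V_x$, with eigenfunctions $\phi/\|\phi\|_2$. Moreover, $\Sigma'=\phi^T\phi$, so $|\Sigma'|\le\|\phi\|_2^2$. The area formula for the rational map $\Sigma$ now shows that
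\[\ee\sum_{z_j\in\lambda D}|\psi_j(x)|^{4-2p}|\psi_j(y)|^{2p}\le\frac1{\pi\lambda^2}\int_{\lambda D}\ee\frac{|\Sigma'|^2|\phi(y)|^{2p}}{\|\phi\|_2^4}\,d^2z\le C|D|S_{xy}^{\,s}.\]
We add the same bound with $x$ and $y$ exchanged, and use $a^2b^2\le a^{4-2p}b^{2p}+b^{4-2p}a^{2p}$ for $a,b\ge0$.
\end{proof}

\section{Proof of Delocalization}\label{delocsec}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For a complex symmetric matrix $A$, or a complex number, we write
\[[A]=\re A\otimes\sigma_3+\im A\otimes\sigma_1.\]
This matrix is real symmetric, anticommutes with $\sigma_2$, and is unitarily equivalent to $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$ by a change of basis in $\cc^2$. For a positive function $\omega$ on $\Lambda$, set
\[\cG=\cG(A,\omega)=([A]-i\omega)^{-1}.\]
Then $\cG=\cG^T$ and $\sigma_2\cG\sigma_2=-\cG^*$. Hence, for every real vector $\xi$, the $2\times2$ matrix $\xi^T\cG\xi$ has the form $[g]+iv$ with $g\in\cc$ and $v\ge0$. In particular, $\cG_{xx}=[g_x]+iv_x$. From now on, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the operator, trace and Hilbert--Schmidt norms. For constant $\omega=\eta$ we have
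\begin{equation}\label{ward}
v_x=\eta\,(A^*A+\eta^2)^{-1}_{xx},\qquad\sum_y\|\cG_{xy}\|_2^2=\frac{2v_x}\eta,\qquad\|\partial_\eta\cG_{xx}\|\le\frac{v_x}\eta.
\end{equation}

If $A=X+\lambda V-z$, the Schur complement formula gives $\cG_{xx}=([\lambda V_x-\Sigma_x]-i\gamma_x)^{-1}$, where
\begin{equation}\label{selfenergy}
[\Sigma_x]+i\gamma_x=[z-X_{xx}]+i\omega_x+\sigma_3\,\xi^T\cG^{(x)}\xi\,\sigma_3,\qquad\xi=(X_{yx})_{y\ne x}.
\end{equation}
Therefore $v_x=\gamma_x/(|\lambda V_x-\Sigma_x|^2+\gamma_x^2)$ and $\ee_\xi\gamma_x=\omega_x+\sum_yS_{xy}v_y^{(x)}$. Comparison with the uniform distribution on a disc centered at $\Sigma_x$ shows that
\begin{equation}\label{single}
\ee_{V_x}v_x\le\frac{\gamma_x}{\lambda^2}\log\Big(1+\frac{\lambda^2}{\gamma_x^2}\Big)\le\frac1\lambda,\qquad\ee_{V_x}|g_x|\le\frac2\lambda.
\end{equation}
Finally, $\omega^{1/2}(\cG-\cG^{(x)})\omega^{1/2}$ has rank and norm at most two. So, for deterministic weights $0\le a\le\omega$,
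\begin{equation}\label{rank}
Y=\sum_ya_yv_y\qquad\text{satisfies}\qquad|Y-Y^{(x)}|\le2.
\end{equation}

\begin{proof}[Proof of \eqref{dos}]
By \eqref{ward} and \eqref{single}, the quantity $N^{-1}\ee\log\det(A^*A+\eta^2)$ differs from its value at $\eta=0$ by at most $2\eta/\lambda$, and the same holds when $X=0$. Switching off $X$ at fixed $\eta$ changes it by at most $2\ee\|X\|_1/(N\eta)\le3/\eta$. Taking $\eta=\sqrt\lambda$ and integrating against $\Delta\varphi$ proves the claim.
\end{proof}

For the rest of the paper we assume the hypotheses of Theorem \ref{deloc} and let $z\in\lambda D$. We introduce a parameter $\theta\in(1/2,1)$, to be chosen later, and set
\[v_*=e^{-\theta\lambda^2/2},\qquad\eta_0=v_*M^{-\epsilon/8}.\]
Note that $v_*^2\ge M^{-1+\epsilon}$ and $M\ge e^{\lambda^2}$. Unless stated otherwise, constants may depend on $d,\alpha,\epsilon,U,D,\theta$, but not on $L,W,\lambda,z$. The following Wegner estimate shows that $v_*$ bounds the typical size of $v_x$.

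\begin{lemma}\label{wegner}
Let $A=X'+\lambda V-\zeta$. Here $\zeta$ is a deterministic complex function on $\Lambda$, and $X'$ is a matrix of the same type as $X$ whose variances do not exceed those of $X$. For deterministic $0\le a\le\omega$,
\[\ee\exp\Big(c\sum_xa_xv_x\Big)\le\exp\Big(C\big\langle a,(1-\sqrt\theta S)^{-1}(v_*+\omega)\big\rangle\Big).\]
The same bound holds for all restrictions of $A$ to subsets of $\Lambda$.
\end{lemma}
\begin{proof}
Define $\gamma_0$ by $\log(1+\lambda^2/\gamma_0^2)=\theta\lambda^2$. For $\gamma\ge\gamma_0$, the first bound in \eqref{single} is at most $\theta\gamma$. For $\gamma<\gamma_0$, it is at most $\theta\gamma+2\lambda^{-2}\gamma\log(\gamma_0/\gamma)\le\theta\gamma+\gamma_0/\lambda^2$. Thus, for $\lambda\ge2$,
\begin{equation}\label{linear}
\ee_{V_x}v_x\le\theta\gamma_x+v_*.
\end{equation}
Let $P(r)$ and $b_x(r)$ be the maxima of $\ee e^{rY}$ and $\ee\,v_xe^{rY}$ over all restrictions, and define $c$ by $e^{2c}\theta=\sqrt\theta$. For $0\le r\le c$, we use \eqref{rank} to replace $Y$ by $Y^{(x)}$, and then average over $V_x$ and $\xi$. This gives
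\[b_x\le\sqrt\theta\,(Sb)_x+e^{2c}(v_*+\omega_x)P,\]
and so $b\le e^{2c}P\,(1-\sqrt\theta S)^{-1}(v_*+\omega)$. Since $P(r)\le1+\int_0^r\langle a,b\rangle$, Gr\"onwall's inequality finishes the proof.
\end{proof}

In particular, for constant $\omega=\eta$ and deterministic $0\le b_x\le1$,
\begin{equation}\label{moments}
\Big\|\sum_xb_xv_x\Big\|_{L^k}\le C_k\Big((v_*+\eta)\sum_xb_x+\frac1\eta\Big).
\end{equation}

We will follow the density of small singular values of $A=H-z$ on the sites where the imaginary part of the potential does not cancel. That is, we consider
\[\varrho(\eta)=\frac1N\sum_xq_xv_x(\eta),\qquad q_x=1\{|\im(\lambda V_x-z)|\ge1\}.\]
At the scale $\eta_0$, this quantity obeys the mean-field prediction.

\begin{proposition}\label{initial}
For large $\lambda$, we have $\ee\varrho(\eta_0)\ge e^{-\lambda^2/2-C\lambda}$.
\end{proposition}
\begin{proof}
Let $\eta=\eta_0$ and $Y=\sum_uS_{xu}v_u$. Since $1/(M\eta)\le v_*$, \eqref{moments} gives $\ee\gamma_x^2\le Cv_*^2$. Hence $\ee\,\gamma_xv_x\le Cv_*^2$ by \eqref{linear}. We have $\cG-\cG^{(y)}=\cG1_y\cG_{yy}^{-1}1_y\cG$ and $\|\cG_{yy}^{-1}\|^2=\gamma_y/v_y$. Together with \eqref{ward}, this implies
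\[|Y-Y^{(y)}|^2\le\frac{\gamma_y}{v_y}\Big(\sum_uS_{xu}\|\cG_{uy}\|_2^2\Big)^2\le\frac{C\gamma_y}{M\eta}\sum_uS_{xu}\|\cG_{uy}\|_2^2.\]
Order the sites and group the random variables as $(V_y,(X_{yu})_{u\le y})$. The Efron--Stein inequality \cite{BLM}, translation invariance and \eqref{ward} yield
\[\operatorname{Var}Y\le\sum_y\ee|Y-Y^{(y)}|^2\le\frac C{M\eta^2}\,\ee\,\gamma_xv_x\le CM^{-1+\epsilon/4}.\]
Furthermore, $|Y-Y^{(x)}|\le C/(M\eta)$ by \eqref{rank}, and
\[\ee\big\|(1-\ee_\xi)\,\xi^T\cG^{(x)}\xi\big\|^2\le C\,\ee\sum_{u,u'}S_{xu}S_{xu'}\|\cG^{(x)}_{uu'}\|_2^2\le\frac{Cv_*}{M\eta}.\]
Put $\bar\gamma=\eta+\ee v_x\le Cv_*$. Since $\eta^2\ge M^{-1+3\epsilon/4}$, these estimates combine with \eqref{selfenergy} and \eqref{single} to give
\[\ee(\gamma_x-\bar\gamma)^2\le CM^{-\epsilon/2}\eta^2,\qquad\ee|\Sigma_x-z|\le C/\lambda.\]
So, with probability at least $1-C/\lambda$, we have $|\gamma_x/\bar\gamma-1|\le1/\lambda$ and $|\Sigma_x-z|\le1$. This event does not involve $V_x$. On it, $\lambda U$ contains the unit disc around $\Sigma_x$, and thus $\ee_{V_x}v_x\ge\lambda^{-2}\gamma_x\log\gamma_x^{-2}$. Consequently,
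\[\bar\gamma\ge\ee v_x\ge(1-C/\lambda)\,\frac{\bar\gamma}{\lambda^2}\log\frac1{4\bar\gamma^2},\]
which forces $\bar\gamma\ge e^{-\lambda^2/2-C\lambda}$. On the same event, $v_x\ge c\bar\gamma/\lambda^2$ for every value of $V_x$. Since $\pp(q_x=1)\ge1/2$, the claim follows.
\end{proof}

The heart of the proof is that $\varrho$ hardly changes below $\eta_0$. We defer the proof of the following theorem to Section \ref{stabsec}.
\begin{theorem}\label{stab}
Let $\beta<\nu<d$. There exists $c_1=c_1(d,\alpha,\nu)>0$ such that for all $k\ge1$
\[\|\varrho(\eta)-\varrho(\eta/2)\|_{L^k}\le C_{k,\nu}\,v_*(\eta/v_*)^{c_1}\]
whenever $v_*(W/L)^\nu\le\eta\le\eta_0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{deloc}]
We only consider values $\eta=2^{-j}\eta_0$, and we may assume that $L$ is large. First apply Theorem \ref{stab} with $\nu=\alpha$. The errors sum to at most
\[Cv_*M^{-c_1\epsilon/8}\le C\exp\big(-(\theta/2+c_1\epsilon/8)\lambda^2\big).\]
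As $c_1$ does not depend on $\theta$, we can fix $\theta$ with $\theta/2+c_1\epsilon/8>1/2$. By Proposition \ref{initial}, for $\lambda\ge\lambda_0$ there is then a number $\varrho_0>0$, independent of $L$ and $z$, such that
\[\ee\varrho(\eta)\ge3\varrho_0\qquad\text{for }v_*(W/L)^\alpha\le\eta\le\eta_0.\]

From here on, constants may depend on $W$ and $\lambda$. We call an event overwhelming if it fails with probability $O(L^{-k})$ for every $k$. Choose $\eta_1\asymp L^{-\alpha/4}$. By \eqref{rank}, resampling one group $(V_y,(X_{yu})_{u\le y})$ changes $\varrho(\eta_1)$ by at most $4/(N\eta_1)$. The bounded differences inequality \cite{BLM} therefore makes $\varrho(\eta_1)\ge2\varrho_0$ overwhelming. Now apply Theorem \ref{stab} with $\nu$ close to $d$ and with large $k$. By Markov's inequality, $\varrho(\eta)\ge\varrho_0$ is overwhelming at some $\eta\asymp L^{-\nu}$.

At this $\eta$, \eqref{selfenergy} gives $\gamma_x\ge\xi^TT\xi$, where $T$ is half the partial trace of $\im\cG^{(x)}$ over $\cc^2$. The real matrix $T\ge0$ is independent of $\xi$ and satisfies $\|T\|\le1/\eta$. By \eqref{rank}, $\tr T\ge N\varrho_0/2$ is overwhelming. The covariance of $\xi$ is bounded below by $cL^{-2\alpha}$, so the lower tail bound for Gaussian quadratic forms gives $\gamma_x\ge cL^{-\beta}$ except with conditional probability $e^{-cN\eta}$. Hence it is overwhelming that $v_x\le1/\gamma_x\le CL^\beta$ for all $x$ and all $z$ in an $\eta$-net of $\lambda D$.

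If $z$ is a point of the net with $|z-z_j|\le\eta$, then $\|A\psi_j\|\le\eta$. By the Cauchy--Schwarz inequality,
\[|\psi_j(x)|^2\le\langle\psi_j,(A^*A+\eta^2)\psi_j\rangle\,(A^*A+\eta^2)^{-1}_{xx}\le2\eta v_x\le CL^{\beta-\nu}.\]
Since $\beta-d=-2(d-\alpha)$, the theorem follows.
\end{proof}

\section{Proof of Stability}\label{stabsec}
This section proves Theorem \ref{stab}. We split off GOE blocks which are strong on the scale $\eta$, but still large enough to be self-averaging. Let $r$ be the largest power of two with $r^\nu\le v_*/\eta$, and put
\[\ell=rW\le L,\qquad n=\ell^d,\qquad\Gamma=\lceil r^{c_0}\rceil,\qquad t=\Gamma\eta/v_*.\]
For bounded $\Gamma$ the theorem follows from \eqref{moments}, so we assume that $\Gamma$ is large. We have $\beta<\nu<d$ and $Mv_*^2\ge1$. Thus, if $c_0=c_0(d,\alpha,\nu)$ is small,
\begin{equation}\label{param}
t\le\Gamma^{-2},\qquad\frac tn\le\min_{|x-y|\le\ell}S_{xy},\qquad n\eta v_*\ge\Gamma^{10},\qquad r\ge\Gamma^{2+6/\beta}.
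\end{equation}
Because $\eta\le\eta_0$, the numbers $n$, $1/\eta$, $1/v_*$ and $e^{\lambda^2}$ are all bounded by $\Gamma^C$.

We write $Y\prec y$, or $Y=O_\prec(y)$, if $\|Y\|_{L^k}\le C_{k,\kappa}\Gamma^\kappa y$ for all $k\ge1$ and $\kappa>0$. This relation is preserved by sums, products, square roots and conditional expectations. Let $1-\delta=2^{-1/\Gamma}$ and $\eta'=(1-\delta)\eta$. We will show that
\begin{equation}\label{goal}
\varrho(\eta)-\varrho(\eta')\prec\delta\,\Gamma^{-1/48}v_*.
\end{equation}
The argument works equally well if $\eta$ is replaced by any number in $[\eta/2,\eta]$, with $\ell,\Gamma,t$ unchanged. Summing $\Gamma$ such estimates proves the theorem with $c_1=c_0/(49\nu)$.

Tile $\Lambda$ by blocks $B$ of side $\ell$. By \eqref{param}, we may write $X=X'+\sqrt t\,\Phi$ with independent summands, where $\Phi$ is a direct sum of GOE blocks with variances $(1+\delta_{xy})/n$. Let $\ee'$ be the expectation over $\Phi$, and let $\langle\cdot\rangle$ be the block-constant function obtained by averaging diagonal entries over each block. With $\cG=\cG(H-z,\eta)$, we define
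\[\Omega=[\zeta]+i\omega=i\eta+t\,\sigma_3\,\ee'\langle\cG\rangle\,\sigma_3,\qquad A'=X'+\lambda V-z,\qquad\cM=\cG(A'-\zeta,\omega).\]
By \eqref{moments}, $\langle v\rangle\prec v_*$. Hence $\omega=\eta+t\,\ee'\langle v\rangle\prec tv_*=\Gamma\eta$. By \eqref{ward} and \eqref{moments}, $\|\langle\cG\rangle\|\le1+\int_\eta^1\langle v(s)\rangle\,ds/s\prec1$, so $\zeta\prec\Gamma^{-2}$. Weighted traces will be measured in units of $\cN=Ntv_*^2$.

\begin{lemma}\label{subord}
We have $\varrho(\eta)-\ee'\varrho(\eta)\prec\Gamma^{-9}v_*$ and
\[\|\ee'\cG-\cM\|_1\prec\Gamma^{-8}Nv_*,\qquad\|\omega^{1/2}(\ee'\cG-\cM)\omega^{1/2}\|_1\prec\Gamma^{-8}\cN.\]
\end{lemma}
\begin{proof}
Let $T$ be independent of $\Phi$, supported in a block $B$, and of norm at most one. The squared gradient of $n^{-1}\tr T\cG$ with respect to the standard Gaussians in $\Phi$ is at most
\[Ctn^{-3}\|\cG T\cG\|_2^2\le Ct\langle v\rangle_B/(n^2\eta^3).\]
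The Gaussian Poincar\'e inequality in $L^k$ thus gives
\begin{equation}\label{poinc}
(1-\ee')\,n^{-1}\tr T\cG\prec\sqrt\Gamma/(n\eta)\le\Gamma^{-9}v_*.
\end{equation}
This proves the first claim. Gaussian integration by parts shows that
\[\ee'\big[\sqrt t\,\Phi\sigma_3\cG\big]=-\ee'\big[(t\sigma_3\langle\cG\rangle\sigma_3+\mathcal T)\cG\big],\]
where $\mathcal T$ is block diagonal with entries $\mathcal T_{xy}=\frac tn\sigma_3\cG_{yx}\sigma_3$. In particular, $\|\mathcal T\|\le2t/(n\eta)$. It follows that
\[\ee'\cG-\cM=\cM\,\ee'[\cE\cG],\qquad\cE=t\sigma_3(1-\ee')\langle\cG\rangle\sigma_3+\mathcal T.\]
Each block of $\cE$ has norm $O_\prec(\Gamma^{-8}\eta)$ by \eqref{poinc}. Hence $\|\cE\cG\|_2^2\prec\Gamma^{-16}\eta Nv_*$ by \eqref{ward}. With $e=\|\ee'\cG-\cM\|_1$, we also have $\eta\|\cM\|_2^2\le\tr\im\cM\le e+O_\prec(Nv_*)$. Therefore
\[e^2\le\big(e+O_\prec(Nv_*)\big)\,O_\prec(\Gamma^{-16}Nv_*),\]
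which is the second claim.

Finally, for any $\kappa,k>0$, the number of sites with $\omega>\Gamma^\kappa tv_*$ is $O_\prec(N\Gamma^{-k})$. All operators involved have norm at most $\Gamma^C$, so these rows and columns are negligible. This gives the third claim.
\end{proof}

Let $\cG',\Omega',\cM'$ be the corresponding objects at $\eta'$. By \eqref{ward}, $\|\cG_{xx}-\cG'_{xx}\|\le C\delta v_x$. We may therefore write
\[\Omega-\Omega'=\delta\omega E,\qquad E=ia+[b],\qquad\widetilde E=\sigma_3E\sigma_3=ia+[\bar b],\]
where $a$ (real) and $b$ (complex) are block-constant and bounded by $C$. Both $E$ and $\widetilde E$ are normal, with $E^*E=\widetilde E^*\widetilde E=a^2+|b|^2=:|E|^2$. Our task is to show that $E$ is small. Set
\[Z=\omega^{-1/2}[A'-\zeta]\omega^{-1/2},\qquad F=\omega^{1/2}\cM\omega^{1/2}=(Z-i)^{-1},\qquad K=\im F=(1+Z^2)^{-1}.\]
Then $K=FF^*=F^*F$, the $2\times2$ matrices $K_{xx}$ are scalar, and $\tr K\prec\cN$ by Lemma \ref{subord}. Since $\omega^{1/2}\cM'\omega^{1/2}=(F^{-1}+\delta E)^{-1}$, the resolvent identity gives
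\begin{equation}\label{expand}
\big\|\omega^{1/2}(\cM-\cM')\omega^{1/2}-\delta FEF\big\|_1\le C\delta^2\tr K\prec\delta^2\cN.
\end{equation}

The next lemma says that self-consistency forces near equality in a Cauchy--Schwarz inequality.
\begin{lemma}\label{satur}
The matrix $J=EF-F^*\widetilde E$ satisfies $\|J\|_2^2\prec\cN/\Gamma$.
\end{lemma}
\begin{proof}
Let $\Theta=2t^{-1}\sum_x|E_x|^2\omega_x^2$. We have $\ee'\langle v\rangle=(\omega-\eta)/t$ and $t^{-1}\eta\sum_x\omega_x\prec\cN/\Gamma$. Thus Lemma \ref{subord} gives
\[\tr|E|^2K=\Theta+O_\prec(\cN/\Gamma).\]
By definition, $t\,\ee'\langle\cG-\cG'\rangle=\delta(\omega\widetilde E-i\eta)$, and so
\[\tr\widetilde E^*\omega\,\ee'(\cG-\cG')=\delta\big(\Theta+O_\prec(\cN/\Gamma)\big).\]
Lemma \ref{subord}, applied at $\eta$ and $\eta'$, and \eqref{expand} turn this into $\tr\widetilde E^*FEF=\Theta+O_\prec(\cN/\Gamma)$. It remains to observe that $\|J\|_2^2=2\tr|E|^2K-2\re\tr\widetilde E^*FEF$.
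\end{proof}

We will use Lemma \ref{satur} through the identity
\begin{equation}\label{JT}
J=F^*TF,\qquad T=ZE-\widetilde EZ+i(E+\widetilde E).
\end{equation}
It first allows us to control $b$. This is where the imaginary part of the potential enters.

\begin{lemma}\label{bsmall}
We have $\tr q|b|^2K\prec\cN/\Gamma$.
\end{lemma}
\begin{proof}
Write $[A'-\zeta]=\cA+X_{\rm out}\sigma_3$, where $\cA$ is block diagonal and $X_{\rm out}$ contains the entries of $X$ between different blocks. Then
\[\omega Z=\cA+\mathcal O,\qquad\mathcal O=\omega^{1/2}X_{\rm out}\omega^{-1/2}\sigma_3.\]
Let $Q=\im(\lambda V-z-\zeta)$. Since $\sigma_3E=\widetilde E\sigma_3$, the real part of $A'-\zeta$ cancels in $\cA E-\widetilde E\cA=2Q\sigma_1[b]$. Multiplying \eqref{JT} by $\omega(Z+i)$ therefore gives
\begin{equation}\label{Qid}
2Q\sigma_1[b]F=(\cA+\mathcal O+i\omega)J-\big(\mathcal OE-\widetilde E\mathcal O+i\omega(E+\widetilde E)\big)F.
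\end{equation}
We restrict this identity to a set $I$ of rows. To define $I$, fix $\kappa>0$ and remove the following three kinds of sites from $\Lambda$.

First, we remove the sites within distance $\ell/\Gamma$ of another block. They form a deterministic fraction $O(1/\Gamma)$ of each block. By \eqref{moments} and Lemma \ref{subord}, they contribute $O_\prec(\cN/\Gamma)$ to $\tr K$.

Second, we remove the blocks in which $\omega>\Gamma^2\eta$, or $|\zeta|>1/2$, or $\|1_B\cA\|>\Gamma^\kappa$. The non-commutative Khintchine inequality bounds the $L^k$-norm of $\|1_BX'1_B\|$ by $C\sqrt{k+\log n}$, so $\|1_B\cA\|\prec1$. Hence a given block is removed with probability $O(\Gamma^{-k})$ for every $k$.

Third, for $2^{j+1}>\ell/\Gamma$, let $X_j$ retain the entries of $X_{\rm out}$ with $2^j\le|x-y|<2^{j+1}$. Consider the rows of $X_j$ in one dyadic cube of side $2^j$. They form a matrix with independent Gaussian entries, at most $C2^{jd}$ non-zero columns, and variances at most $CM^{-1}(2^j/W)^{-2\alpha}$. Its norm is at most $C(2^j/W)^{-\beta/2}$ except with probability $e^{-2^j}$. We remove the cubes where this fails, which affects a given site with probability $O(e^{-c\Gamma})$. For each $j$, a column meets boundedly many cubes. Thus $\|1_IX_{\rm out}\|\le C(r/\Gamma)^{-\beta/2}\le C\Gamma^{-3}$.

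Since $K\le1$, the last two removals are negligible, and $\tr1_{I^c}K\prec\cN/\Gamma$. On $I$ we have $\eta\le\omega\le\Gamma^2\eta\le1/\Gamma$ and $|Q|\ge q/2$. As $\omega\ge\eta$ everywhere, also $\|1_I\mathcal O\|\le C\Gamma^{-2}$. Now \eqref{Qid} yields
\[\|1_Iq|b|F\|_2\le C\Gamma^\kappa\|J\|_2+C\Gamma^{-1}\|F\|_2.\]
The claim follows from Lemma \ref{satur}, because $\kappa$ was arbitrary.
\end{proof}

To control $a$, we must rule out that $\tr K$ is carried by large eigenvalues of $Z$. This requires a Wegner estimate at the random parameters $\zeta$ and $\omega$.

\begin{lemma}\label{uniform}
For $1\le s\le\Gamma$, the matrix $K_s=s^2/(s^2+Z^2)$ satisfies $\tr K_s\prec s\cN$.
\end{lemma}
\begin{proof}
Consider all block-constant functions $\hat\zeta,\hat\omega$ with $|\hat\zeta|\le\Gamma^C$ and $\Gamma^{-C}\le\hat\omega\le\Gamma^C$. Let $\Xi$ be the supremum, over these functions, of the positive part of
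\[\sum_x\hat\omega_xv_x(A'-\hat\zeta,\hat\omega)-C_1\sum_x\hat\omega_x(v_*+\hat\omega_x).\]
For large $C_1$, Lemma \ref{wegner} shows that, at each fixed choice, this expression exceeds $y$ with probability at most $e^{-cy}$. The expression is $N\Gamma^C$-Lipschitz in the maximum norm. Hence a net of cardinality $\Gamma^{CN/n}$ determines $\Xi$ up to an error $N/n$. A union bound gives $\Xi\prec N/n\le\cN$. Taking $\hat\zeta=\zeta$ and $\hat\omega=s\omega$, we conclude that
\[\tr K_s=2\sum_xs\omega_xv_x(A'-\zeta,s\omega)\prec s\cN+s^2t\cN+\cN\prec s\cN.\qedhere\]
\end{proof}

\begin{lemma}\label{Esmall}
We have $\tr q|E|^2K\prec\cN\Gamma^{-1/12}$.
\end{lemma}
\begin{proof}
Let $\chi$ be the indicator of the blocks in which $\tr1_BqK\ge\Gamma^{-1/2}\tr1_BK$. By this definition and Lemma \ref{bsmall},
\[\tr(1-\chi)qK\prec\cN\Gamma^{-1/2},\qquad\|\chi[b]F\|_2^2\prec\cN\Gamma^{-1/2}.\]
It therefore suffices to bound $\tr\chi a^2K$.

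By \eqref{JT}, $\|J\|_2=\|K^{1/2}TK^{1/2}\|_2$. Since $K$ is real symmetric, this norm does not increase if we replace $T$ by the antisymmetric part of its entrywise imaginary part. That matrix is $Za-aZ$, and so
\begin{equation}\label{comm}
\|aF^*-F^*a\|_2=\|aF-Fa\|_2=\|F(Za-aZ)F\|_2\le\|J\|_2.
\end{equation}
Put $e=\|\chi[b]F\|_2+2\|J\|_2\prec\cN^{1/2}\Gamma^{-1/4}$. We have $\chi F^*\widetilde E=\chi EF-\chi J$ and $\|\chi aF\|_2=\|\chi aF^*\|_2$. Thus \eqref{comm} gives $\|\chi F^*\widetilde E\|_2\le\|\chi F^*a\|_2+e$. On the other hand,
\[\|\chi F^*\widetilde E\|_2^2=\|\chi F^*a\|_2^2+\|\chi F^*[\bar b]\|_2^2.\]
Hence $\|\chi F^*[\bar b]\|_2^2\le Ce\|F\|_2+e^2\prec\cN\Gamma^{-1/4}$. Every term on the right of
\[-2\chi aK=\chi J-\chi[b]F+\chi F^*[\bar b]+i\chi(F^*a-aF^*)\]
has now been estimated, and we obtain $\tr\chi a^2K^2\prec\cN\Gamma^{-1/4}$.

Distinguishing between $|Z|\le s$ and $|Z|>s$ shows that $K\le2s^2K^2+2s^{-2}K_s$. By Lemma \ref{uniform},
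\[\tr\chi a^2K\prec\cN\big(s^2\Gamma^{-1/4}+s^{-1}\big),\]
and we choose $s=\Gamma^{1/12}$.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
By the first claim of Lemma \ref{subord}, it is enough to estimate
\[2N\,\ee'\big(\varrho(\eta)-\varrho(\eta')\big)=\im\tr q\,\ee'(\cG-\cG').\]
In the blocks with $\omega\le\Gamma^{-1/48}tv_*$ we have $\ee'\langle v\rangle\le\Gamma^{-1/48}v_*$. As $|v_x(\eta)-v_x(\eta')|\le C\delta v_x(\eta)$, these blocks contribute at most $C\delta\Gamma^{-1/48}Nv_*$.

Let $f=q/\omega$ on the other blocks and $f=0$ elsewhere, so that $\|f\|\,\cN\le\Gamma^{1/48}Nv_*$. By Lemma \ref{subord} and \eqref{expand}, the other blocks contribute
\[\delta\im\tr fFEF+O_\prec\big(\Gamma^{-8}Nv_*+\delta^2\Gamma^{1/48}Nv_*\big).\]
Finally, $FEF=FJ+K\widetilde E$, so Lemmas \ref{satur} and \ref{Esmall} give
\[|\tr fFEF|\le\|f\|\,(\tr K)^{1/2}\Big(\|J\|_2+\big(\tr q|E|^2K\big)^{1/2}\Big)\prec\Gamma^{-1/48}Nv_*.\]
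Since $\delta\asymp1/\Gamma$, this proves \eqref{goal} and hence Theorem \ref{stab}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157:245--278, 1993.
\bibitem{Bia} P.~Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.}, 46:705--718, 1997.
\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{CW} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb{R}^n$. \emph{Math. Res. Lett.}, 8:233--248, 2001.
\bibitem{CEH} G.~Cipolloni, L.~Erd\H{o}s, and J.~Henheik. On a Rosenzweig--Porter-type model. arXiv:2607.02446.
\bibitem{DK} G.~De~Tomasi and I.~M. Khaymovich. Non-Hermiticity induces localization: good and bad resonances in power-law random banded matrices. \emph{Phys. Rev. B}, 108:L180202, 2023. arXiv:2302.00015.
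\bibitem{Duc} R.~Ducatez. Random centers of localization for random operators. arXiv:2406.07035.
\bibitem{FYY} J.~Fan, F.~Yang, and J.~Yin. Localization lengths of power-law random band matrices. arXiv:2604.12248.
\bibitem{Gir} V.~L. Girko. Circular law. \emph{Theory Probab. Appl.}, 29:694--706, 1985.
\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.}, 162:711--775, 2005.
\bibitem{Han} Y.~Han. Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices. arXiv:2612.04018.
\bibitem{JS} H.~Jiang and Y.~Shi. Localization for Anderson models with power-law hopping at non-subcritical decay exponents. arXiv:2612.05335.
\bibitem{Lev} L.~S. Levitov. Delocalization of vibrational modes caused by electric dipole interaction. \emph{Phys. Rev. Lett.}, 64:547--550, 1990.
\bibitem{MFDQS} A.~D. Mirlin, Y.~V. Fyodorov, F.-M. Dittes, J.~Quezada, and T.~H. Seligman. Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices. \emph{Phys. Rev. E}, 54:3221--3230, 1996.
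\bibitem{SW} B.~Simon and T.~Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.}, 39:75--90, 1986.
\bibitem{vSW1} P.~von Soosten and S.~Warzel. The localization transition in the ultrametric ensemble. arXiv:1705.04165.
\bibitem{vSW2} P.~von Soosten and S.~Warzel. Delocalization and continuous spectrum for ultrametric random operators. arXiv:1811.10517.
\bibitem{Weg} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B}, 44:9--15, 1981.
\end{thebibliography}
\end{document}
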